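\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}
\usepackage[top=25mm,right=30mm,bottom=25mm,left=30mm]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\AAA}{\mathsf{A}}
\newcommand{\SSS}{\mathsf{S}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\nc}[1]{\langle\!\langle #1\rangle\!\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{conj}{Conjecture}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{corB}{Corollary B}
\numberwithin{equation}{section}

\begin{document}

\title{Surjective word maps on alternating groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 20D06; Secondary 20B30, 20F05, 20E26}

\begin{abstract}
Shalev has conjectured that a word which is not a proper power is surjective on all sufficiently large alternating groups. We prove this for every such word whose one-relator group is virtually free-by-cyclic. This covers all small cancellation words, hence all but an exponentially small proportion of the words of a given length, and all words of primitivity rank at least three.

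Together with recent structure theorems for one-relator groups, it gives the conjecture for every word whose one-relator group has no Baumslag--Solitar subgroup.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be a free group of finite rank $d\ge2$. A word $w\in F$ defines a map $G^d\to G$ on every group $G$, and the image $w(G)$ is a normal subset. Much recent work shows that this subset is large when $w\ne1$ is fixed and $G$ is a large finite simple group. The commutator map is surjective on every nonabelian finite simple group \cite{Or,LOST}. For any two non-trivial words one has
\begin{equation}\label{waring}
w_1(G)w_2(G)=G
\end{equation}
once $|G|$ is large enough \cite{LS,LST1}.

In \cite{LST2}, Larsen, Shalev and Tiep asked whether the size of the two factors is enough to explain \eqref{waring}. They showed that it is, apart from the identity element, for groups of Lie type of bounded rank. For alternating groups it is not: two normal subsets of positive density can have a product containing no $3$-cycle.

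Behind these results lies the question of whether a single factor suffices. Proper powers are clearly exceptions, and Shalev has conjectured that in large rank there are no others (see \cite{BGK} and \cite[Conjecture~4.6]{Lie}).

\begin{conj}
If $w\neq 1$ is not a proper power, then $w(G)=G$ whenever $G$ is an alternating group of sufficiently large degree or a finite simple group of Lie type of sufficiently large rank.
\end{conj}

Some restriction on the rank is necessary \cite{JLO}, and the threshold must depend on $w$ \cite{Lu}. For alternating groups the conjecture is known for special words, such as the commutator and the products of two words in disjoint variables. For a general word, Larsen and Shalev \cite{LS} proved that $|w(\AAA_n)|\ge n^{-4-\epsilon}|\AAA_n|$ for large $n$, and Schneider and Thom \cite{ST} proved that $w(\AAA_n)$ becomes dense in the Hamming metric. The analogue of the conjecture for infinite symmetric groups is a theorem of Lyndon; see \cite{DM}.

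We relate the conjecture to the one-relator group $G_w=F/\nc{w}$. A group is \emph{free-by-cyclic} if it has a free normal subgroup, possibly of infinite rank, with infinite cyclic quotient. Our main result is the following.

\begin{thmA}
Suppose that $w\ne1$ is not a proper power and that $G_w$ has a free-by-cyclic subgroup of finite index. Then $w(\AAA_n)=\AAA_n$ for all sufficiently large $n$.
\end{thmA}

By the work of Kielak and Linton \cite{KL}, this hypothesis holds very often.

\begin{corB}
Let $w\ne1$ be a cyclically reduced word which is not a proper power. Then $w(\AAA_n)=\AAA_n$ for all sufficiently large $n$ in each of the following cases.
\begin{enumerate}[\rm(i)]
\item $w$ satisfies the small cancellation condition $C'(1/6)$.
\item $w$ has primitivity rank at least $3$, that is, $w$ belongs to a basis of every subgroup of $F$ of rank at most $2$ which contains it.
\item $G_w$ has no subgroup $\langle a,b\mid b^{-1}a^rb=a^s\rangle$ with $rs\ne0$.
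\end{enumerate}
\end{corB}

Part (iii) depends on the recent preprints \cite{OA1,OA2}; nothing else in the paper does. The hypotheses of (i) fail for only an exponentially small proportion of the cyclically reduced words of a given length \cite{AO}. Thus the conjecture for alternating groups holds for almost all words, and even for almost all words in $[F,F]$. Theorem~A also applies to many words outside (iii), for instance the Engel words $[x,y,\ldots,y]$, whose groups are themselves free-by-cyclic.

We do not settle the whole conjecture. Groups of Lie type are not treated here. For the words not covered by Theorem~A, our arguments leave finitely many cycle types undecided (not counting fixed points).

As in \cite{LST2}, the critical elements are those of small support. To make $w$ a given permutation $\sigma$ of small support, we must find a finite set on which the relation $w=1$ fails at a few points only, in a prescribed way. An infinite set of this kind always exists, and it carries a near action of $G_w$ in the sense of \cite{Co}. We show that for a free-by-cyclic group the failure can be concentrated in the stable letter. Writing $\sigma$ as a product of two conjugate involutions then allows us to close up the infinite set without creating new failures. This is done in Section~2, and it is the only place where the hypothesis on $G_w$ is used.

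Sections~3--5 deal with permutations of large support. Section~3 treats long cycles by surgery on Schreier graphs. Section~4 contains three lemmas on one-relator groups, one of which rests on Linton's subgroup separability theorem \cite{Lin}. These are used in Section~5, together with the Magnus--Moldavanskii induction, to treat permutations with many cycles of the same length. The proofs are completed in Section~6.

\subsection*{Notation}
Permutations act on the right, and $[a,b]=a^{-1}b^{-1}ab$. A \emph{type} is a finite multiset of positive integers, regarded as a cycle type. We write $+$ for the union of types and $m^k$ for the type with $k$ parts equal to $m$. A type is \emph{even} if it is the type of an even permutation.

Free groups come with a fixed basis, whose members are called generators. A finite $F$-set is \emph{even} if every generator acts as an even permutation. Let $\cM(w)$ be the set of types of $w$ on even finite $F$-sets. It is closed under $+$ and contains $1^k$ for all $k$. An element of $\AAA_n$ lies in $w(\AAA_n)$ if and only if its type lies in $\cM(w)$.

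\section{Permutations of bounded support}

The aim of this section is to prove the following.

\begin{thm}\label{small}
Let $w$ be as in Theorem~A and let $\tau$ be an even type. Then $\tau+1^k\in\cM(w)$ for all sufficiently large $k$.
\end{thm}

\subsection{Free-by-cyclic groups}
Let $K=E\rtimes\langle t\rangle$ be a finitely presented group, with $E$ free and $t$ of infinite order. We call $Et^i$ the $i$th \emph{level} of $K$.

The group $K$ has a finite presentation whose generators are $t$ and the elements of a finite set $S\subset E$, and whose relations have the form
\begin{equation}\label{pres}
v=1\quad(v\text{ a word in }S)\qquad\text{or}\qquad at=tb\quad(a,b\in S).
\end{equation}
To see this, start with any finite presentation on $t$ and elements $a$ of $E$, rewrite the relators in terms of the conjugates $t^{-i}at^i$, and adjoin finitely many of these as generators. We may require $S$ to contain any given finite subset of $E$.

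Let $\widehat M$ be the group of all functions $K\to\Z$, made a left $K$-module by $(\gamma f)(k)=f(k\gamma)$. Let $M$ be the submodule of finitely supported functions. Since $\widehat M$ is coinduced, $H^i(H,\widehat M)=0$ for all $i\ge1$ and all $H\le K$.

Call $g\in\widehat M$ \emph{almost invariant} if $eg-g\in M$ for all $e\in E$. For such a $g$ there is a unique derivation $d_g\colon K\to\widehat M/M$ which vanishes on $E$ and sends $t$ to $g+M$. Every derivation $K\to\widehat M/M$ which vanishes on $E$ has this form.

\begin{lem}\label{normal}
Every derivation $K\to\widehat M/M$ is cohomologous to $d_g$ for some almost invariant function $g$ supported on $E$.
\end{lem}

\begin{proof}
We have $H^1(E,\widehat M)=0$, and $H^2(E,M)=0$ because $E$ is free. Hence $H^1(E,\widehat M/M)=0$, and the derivation is cohomologous to some $d_g$. Let $g_i$ be the part of $g$ supported on level $i$. Right multiplication by $E$ preserves levels, so the sum of any family of the $g_i$ is almost invariant.

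Put $g'=\sum_{|i|>R}g_i$. If $R$ is large, then $ag'=g'$ for all $a\in S$. The assignment $t\mapsto g'$, $S\mapsto0$ then respects the relations \eqref{pres}, so it defines a derivation $K\to\widehat M$. This derivation is principal, and therefore so is $d_{g'}$. We may thus assume that $g$ is supported on finitely many levels.

If $f$ is almost invariant, then $d_{tf}-d_f$ is the principal derivation defined by $f$. So $d_{g_i}$ is cohomologous to $d_{t^ig_i}$, and $t^ig_i$ is supported on $E$.
\end{proof}

The next lemma is a variant of Baumslag's theorem \cite{Ba} that $K$ is residually finite. Its proof views $\Hom(E,\Sym(T))$ as a shift of finite type, as in \cite{SW}.

\begin{lem}\label{periodic}
Let $T$ be a finite $E$-set and $\Sigma\subset E$ a finite subset. For infinitely many $N$ there is a $K$-set $\Omega=\bigsqcup_{i\in\Z/N}Tt^i$ in which $T$ is $E$-invariant and the elements of $\Sigma$ act on $T$ in the given way.
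\end{lem}

\begin{proof}
Take a presentation \eqref{pres} with $S\supseteq\Sigma$. For $\rho\in\Hom(E,\Sym(T))$, define $\rho_i\colon S\to\Sym(T)$ by $\rho_i(a)=\rho(t^{-i}at^i)$. By the Reidemeister--Schreier process, the sequences $(\rho_i)_{i\in\Z}$ which arise are exactly those in which every pair $(\rho_i,\rho_{i+1})$ satisfies a certain condition independent of $i$.

Choose $\rho$ at random by sending a basis of $E$ to independent uniform permutations. The resulting measure does not depend on the basis. Indeed, a finite subset of a second basis generates a free factor of the subgroup generated by some finite subset of the first, so its images are also independent and uniform. In particular, the measure is invariant under conjugation by $t$.

With positive probability, $\rho_0$ is the given action of $S$. By Poincar\'e recurrence, for infinitely many $N$ there is a $\rho$ for which $\rho_0$ and $\rho_N$ both equal this action. Repeating $\rho_0,\ldots,\rho_{N-1}$ periodically gives an action of $E$ on $T$ which extends to $E\rtimes\langle t^N\rangle$, with $t^N$ acting trivially. Let $\Omega$ be the induced $K$-set.
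\end{proof}

\subsection{Closing up an infinite action}
Fix an even permutation $\sigma$ of a finite set $\Delta$.

\begin{lem}\label{invol}
There exists $j\in\Sym(\Delta)$ with $j^2=1$ such that the elements $j\sigma^c$, $c\in\Z$, are all conjugate in $\Sym(\Delta)$.
\end{lem}

\begin{proof}
Identify each cycle of $\sigma$ with a group $\Z/l$ on which $\sigma$ adds $1$. The number of cycles of even length is even. Let $j$ be $z\mapsto 1-z$ on half of these, and $z\mapsto-z$ on all the other cycles. Then $(j\sigma^c)^2=1$ for every $c$. Moreover, $j\sigma^c$ has one fixed point on each cycle of odd length, two on half of the cycles of even length, and none on the rest.
\end{proof}

Let $g$ be an almost invariant function supported on $E$, and put $j_k=j\sigma^{g(k)}$ for $k\in E$. Fix a presentation \eqref{pres}, and let $\Psi$ be the free group on $S\cup\{t\}$. We let $\Psi$ act on $\Omega_\infty=K\times\Delta$ by
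\begin{equation}\label{model}
(k,z)a=(ka,z)\quad(a\in S),\qquad
(k,z)t=\begin{cases}(kt,zj_k)&\text{if }k\in E,\\ (kt,z)&\text{otherwise.}\end{cases}
\end{equation}

\begin{lem}\label{close}
There is a finite set $B_0\subset\Omega_\infty$ with the following property. For every finite set $B$ with $B_0\subseteq B\subset\Omega_\infty$, there exist a finite $\Psi$-set $\Omega$ and an injection $\iota\colon B\to\Omega$ such that
\begin{enumerate}[\rm(a)]
\item $\iota(y)s=\iota(ys)$ whenever $s\in S\cup\{t\}$ and $y,ys\in B$;
\item the relations \eqref{pres} hold at every point of $\Omega\smallsetminus\iota(B_0)$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix a basis of $E$ and consider its Cayley tree. Only finitely many basis letters occur in the elements of $S$. Call an edge $k\to kx$ \emph{singular} if $x$ is one of these letters and $g(k)\ne g(kx)$. As $g$ is almost invariant, there are finitely many singular edges. Let $D_0$ be the finite set of $k\in E$ such that, for some $a\in S$, the path from $k$ spelling $a$ crosses a singular edge. Put $B_0=D_0\times\Delta$.

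Given $B$, choose $R\ge0$ and a finite subtree $D$ such that
\[
B\subseteq B':=\Bigl(\bigcup_{|i|\le R}Dt^i\Bigr)\times\Delta,
\]
and such that $D$ contains $1$ and all paths which start in $D_0$ and spell an element of $S$. Add labelled edges between the vertices of $D$ so that each basis letter defines a permutation of $D$.

We lift this action of $E$ to $T=D\times\Delta$. For an edge $k\to k'$ labelled $x$, set $(k,z)x=(k',z\alpha)$. Here $\alpha=1$ if the edge belongs to the tree. For an added edge, $\alpha$ is any permutation with $j_k\alpha=\alpha j_{k'}$; one exists by Lemma~\ref{invol}.

Define $\beta\in\Sym(T)$ by $(k,z)\beta=(k,zj_k)$. Then $\beta$ commutes with $x$ along every added edge, and along every tree edge whose ends have the same value of $g$. Let $a\in S$. A path in the completed graph which spells $a$ and crosses a singular edge must start in $D_0$, by the choice of $D$. Therefore
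\begin{equation}\label{commute}
ya\beta=y\beta a\qquad(a\in S,\ y\in T\smallsetminus B_0).
\end{equation}

Apply Lemma~\ref{periodic} with $\Sigma=S\cup D$ and $N>2R$, obtaining a finite $K$-set $\Omega\supseteq T$. Extend $\beta$ by the identity outside $T$. Since $T$ is $E$-invariant, \eqref{commute} now holds for all $y\in\Omega\smallsetminus B_0$.

Using the action of $K$, define $\iota(k,z)=(1,z)k$. For $e\in D$ we have $\iota(et^i,z)=(e,z)t^i$. Hence $\iota$ is injective on $B'$, it is the identity on $T$, and it maps $B'\smallsetminus T$ outside $T$.

Finally, let $\Psi$ act on $\Omega$ with the elements of $S$ acting as they do in $K$, and with $t$ acting as $\beta t$. Comparison with \eqref{model} gives (a). The relations involving only $S$ hold everywhere. A relation $at=tb$ becomes $a\beta t=\beta tb$, and the right hand side equals $\beta at$. So (b) follows from \eqref{commute}.
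\end{proof}

\begin{prop}\label{transplant}
Let $\Phi$ be a free group of finite rank, $u\mapsto\bar u$ an epimorphism $\Phi\to K$ with kernel $N$, and $d\colon\Phi\to\widehat M$ a derivation with $d(N)\subseteq M$. Let $\Phi$ act on $\Omega_\infty$ by
\[
(k,z)u=\bigl(k\bar u,\,z\sigma^{d(u)(k)}\bigr).
\]
Given $u_1,\ldots,u_r\in N$, there is a finite $\Phi$-set on which each $u_i$ has the same lengths of non-trivial cycles, with multiplicities, as on $\Omega_\infty$.
\end{prop}

\begin{proof}
Modulo $M$, the derivation $d$ factors through $K$. Adding a principal derivation to $d$ replaces the action by a conjugate one. By Lemma~\ref{normal}, we may therefore assume that $d$ induces $d_g$, with $g$ supported on $E$.

Let $\Psi$ act on $\Omega_\infty$ by $(k,z)a=(ka,z)$ and $(k,z)t=(kt,z\sigma^{g(k)})$. If an element of $\Phi$ and an element of $\Psi$ have the same image in $K$, then they act in the same way outside a finite set. Now conjugate both actions by the permutation which applies $j$ to the second coordinate on all levels $\le0$. The action of $\Psi$ becomes \eqref{model}. Thus each generator $x$ of $\Phi$ acts on $\Omega_\infty$ as $f_xv_x$, where $v_x\in\Psi$ has image $\bar x$ in $K$ and $f_x$ is a permutation of finite support.

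Let $C$ be the union of $B_0$ and the supports of all the $f_x$ and $u_i$. This set is finite. Apply Lemma~\ref{close} to a finite set $B\supseteq C$, to be specified. Use $\iota$ to transport the $f_x$ to $\Omega$, and let $x$ act on $\Omega$ as $f_xv_x$.

We measure distances in the Schreier graphs of $\Psi$. Let $v_i\in\Psi$ be obtained from $u_i$ by substituting $v_x$ for $x$. Then $v_i$ is a product of conjugates of the relators \eqref{pres} and their inverses. Consequently there is a constant $R$, independent of $B$, such that every point of $\Omega$ at distance more than $R$ from $\iota(C)$ is fixed by $v_i$ and has the same image under $u_i$ as under $v_i$.

Let $C'$ be the $R$-neighbourhood of $C$ in $\Omega_\infty$. Choose $B$ to contain $C'$ and all points visited when the words $u_i$, written in the $f_x$ and the generators of $\Psi$, are applied to points of $C'$. By (a), $\iota(C')$ is the $R$-neighbourhood of $\iota(C)$, so the $u_i$ fix every point outside it. Also by (a), $\iota(y)u_i=\iota(yu_i)$ for $y\in C'$. The proposition follows.
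\end{proof}

\begin{proof}[Proof of Theorem~\ref{small}]
Let $\sigma$ have type $\tau$. Let $K$ be a free-by-cyclic subgroup of finite index in $G_w$; it is finitely presented. Let $\Phi$ be its preimage in $F$, and put $N=\nc{w}$. Write $F=\bigsqcup_{i=1}^r\Phi c_i$ and $u_i=c_iwc_i^{-1}$.

Since $w$ is not a proper power, Lyndon's identity theorem \cite{Ly} says that $N/[N,N]$ is a free $\Z G_w$-module with basis $w$. It is therefore a free $\Z K$-module with basis $u_1,\ldots,u_r$. Consider the $K$-homomorphism $N/[N,N]\to M$ which sends $u_1$ to the characteristic function of $\{1\}$ and the other $u_i$ to $0$. By the exact sequence
\[
H^1(\Phi,\widehat M)\longrightarrow\Hom_K(N/[N,N],\widehat M)\longrightarrow H^2(K,\widehat M)=0,
\]
it extends to a derivation $d\colon\Phi\to\widehat M$.

In the corresponding action on $\Omega_\infty$, the element $u_1$ acts as $\sigma$ on $\{1\}\times\Delta$ and fixes all other points, while $u_2,\ldots,u_r$ act trivially. Let $\Omega$ be the finite $\Phi$-set given by Proposition~\ref{transplant}, and let $Y=\bigsqcup_i\Omega c_i$ be the induced $F$-set. As $w$ acts on $\Omega c_i$ in the way that $u_i$ acts on $\Omega$, the non-trivial cycles of $w$ on $Y$ have the same lengths as those of $\sigma$.

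The sign character of $Y$ is trivial on $w$. Adjoin two points on which $F$ acts through this character. The result is an even $F$-set, to which we may add any number of fixed points.
\end{proof}

\section{Long cycles}

From now on, $w\ne1$ is any word which is not a proper power.

\begin{prop}\label{long}
For every type $\tau$ there is an integer $L(\tau)\ge1$ such that $\cM(w)$ contains every even type $\tau+(l_1,\ldots,l_s)$ with $s\ge1$, $l_1\ge L(\tau)$ and $l_2,\ldots,l_s\ge L(\emptyset)$.
\end{prop}

We may assume that $w$ is cyclically reduced, of length $\ell$, and we discard the generators which do not occur in it. Since $w$ is neither a proper power nor conjugate to its inverse,
\begin{equation}\label{distinct}
\text{the $2\ell$ cyclic permutations of $w$ and $w^{-1}$ are distinct words.}
\end{equation}

A \emph{graph} will be a finite directed graph with edges labelled by generators, in which at most one edge of each label enters, and at most one leaves, each vertex. Every graph can be completed to an $F$-set by adding edges. A \emph{$w$-loop} is a closed path labelled by a positive power of $w$. Each cycle of $w$ on an $F$-set traces out a $w$-loop.

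Let $x$ be a generator and $e$ an $x$-edge in the Cayley tree of $F$. Number the occurrences of $x^{\pm1}$ in $w$. Let $P_i$ be the path labelled $w^5$ which crosses $e$ at the $i$th occurrence in the middle copy of $w$. Let $T_x$ be the union of the $P_i$; we call $e$ its \emph{central edge}. By \eqref{distinct}, two different paths $P_i$ share fewer than $\ell$ edges. So the first and last copies of $w$ on $P_i$ meet none of the other paths.

Fix one generator $x$ and take four copies of $T_x$, with central edges $e_1,\ldots,e_4$. Join the four copies of $P_1$, end to start, in the order $1,2,3,4$. For each $i>1$, join the four copies of $P_i$ in the order $1,3,2,4$. The result is a graph, which we call the \emph{handle}, made up of paths $Q_i$ labelled $w^{20}$. We \emph{mark} the initial vertex of $Q_1$.

\begin{lem}\label{handle}
Let $Y$ be an even $F$-set containing $k$ disjoint handles, and let $\pi$ be an even permutation of their marked points. Then the type of $\pi w$ lies in $\cM(w)$.
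\end{lem}

\begin{proof}
Let $\alpha,\beta\in\SSS_k$. Permute the terminal vertices of the $k$ copies of $e_1,e_2,e_3,e_4$ by $\alpha^{-1},\beta^{-1},\alpha,\beta$ respectively. The new $F$-set is again even.

A $w$-loop can cross one of these edges only while following some $Q_i$. For $i>1$, the four passages from one handle to another cancel. For $i=1$, their product is $[\alpha^\epsilon,\beta^\epsilon]$, where $\epsilon=\pm1$ is the exponent of the first occurrence of $x$. By \cite{Or}, we can choose $\alpha,\beta$ so that this commutator is $\pi$. The new type of $w$ is then the type of $\pi w$.
\end{proof}

Next we define a graph $P$. Take the disjoint union of the trees $T_x$ over all generators $x$. At the end of each $P_i$ attach a handle by the start of its path $Q_1$. At the start of each $P_i$ attach another handle by the end of its path $Q_1$. The central edges of the original trees are called the \emph{ports} of $P$.

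The graph $P$ contains no $w$-loop. Indeed, cutting $P$ at the joining vertices inside the handles leaves a forest, so such a loop would pass through one of these vertices. It would then run along a whole copy of $w$ in some $Q_i$. By \eqref{distinct}, it would follow $Q_i$ in step, and so would eventually reach a vertex of valence one.

\begin{lem}\label{few}
For some $k$, there is a finite $F$-set $X$ which contains $k$ disjoint copies of $P$ and on which $w$ has fewer than $k$ cycles.
\end{lem}

\begin{proof}
Form $P^+$ by attaching trees of depth $\ell$ to $P$, so that no edges are missing at vertices of depth less than $\ell$. Complete $P^+$ to an $F$-set $Y$ by adding new edges. Each $w$-loop in $Y$ spells a non-empty word in the new edges.

This word is cyclically reduced. Otherwise the loop would enter $P^+$ along a new edge, follow a non-trivial reduced closed path in $P^+$, and leave along the same edge. The first $\ell$ and last $\ell$ letters of that closed path would be mutually inverse words, contrary to \eqref{distinct}.

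Let $c$ be the number of cycles of $w$ on $Y$. Choose a finite quotient $Q$ of the free group on the new edges in which each of the $c$ corresponding words has order greater than $c$. The associated covering of $Y$ contains $|Q|$ disjoint copies of $P$, and $w$ has at most $c|Q|/(c+1)$ cycles on it.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{long}]
For each part $c$ of $\tau$ take a circle labelled $w^c$, and complete the disjoint union of these circles to an $F$-set $Y_\tau$. By \eqref{distinct}, the only $w$-loops inside the circles are the obvious ones, which give cycles of type $\tau$.

For large $n$, form an $F$-set of size $n$ from $Y_\tau$, fewer than $|X|$ fixed points, and copies of $X$. If $n$ is large enough, the number of copies of $P$ exceeds the number of cycles of $w$ by at least two.

To \emph{switch} two edges with the same label means to exchange their terminal vertices. For every cycle of $w$ other than those coming from the circles, choose an edge of its $w$-loop lying outside the circles and the copies of $P$. Switch each chosen edge with a port, using a different copy of $P$ each time. Then, for each generator which now acts as an odd permutation, switch its ports in two unused copies of $P$.

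We obtain an even $F$-set in which the circles and handles are intact. Every $w$-loop outside the circles crosses a switched edge. One end of that edge is an end of a former port. So just before or just after the crossing, the loop follows some $P_i$ and the adjoining $Q_1$. Hence every cycle of $w$ contains a marked point, except for the cycles of type $\tau$, which contain none.

Choose $L(\tau)$ so that this construction is possible for all $n\ge L(\tau)$. Take such a set of size $|\tau|+l_1$ for $\tau$, and such sets of sizes $l_2,\ldots,l_s$ for the empty type. On their union, there is a permutation $\pi$ of the marked points such that $\pi w$ has type $\tau+(l_1,\ldots,l_s)$. Both $w$ and $\pi w$ are even, so $\pi$ is even, and Lemma~\ref{handle} applies.
\end{proof}

\section{Three lemmas on one-relator groups}

Let $W\ne1$ be a cyclically reduced word, not a proper power, in a free group $F_1$ of finite rank. Put $\Gamma_m=F_1/\nc{W^m}$ for $m\ge1$. Let $A\le F_1$ be generated by a set of generators which omits one occurring in $W$. We use the following classical facts.
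\begin{itemize}
\item The group $A$ embeds in every $\Gamma_m$ (the Freiheitssatz \cite{LyS}).
\item The presentation complex of $\Gamma_1$ is aspherical \cite{Ly}.
\item No proper non-empty subword of a cyclic permutation of $W$ is trivial in $\Gamma_1$ \cite{We}.
\item Every non-trivial finitely generated subgroup of $\Gamma_1$ maps onto $\Z$ \cite{Br,Ho}. Hence $\Z\Gamma_1$ has no zero divisors \cite{Hi}.
\end{itemize}

After a cyclic permutation we can write
\begin{equation}\label{syll}
W=u_1z_1u_2z_2\cdots u_rz_r,
\end{equation}
where $u_j\in A$ may be trivial and $z_j$ is a generator outside $A$ or the inverse of one. Indices are taken modulo $r$. Let $W_j$ be the cyclic permutation of $W$ starting with $u_jz_j$. For $k\ne j$, let $p_{jk}=u_jz_j\cdots u_{k-1}z_{k-1}$ be the corresponding prefix of $W_j$.

\begin{lem}\label{coset}
For $j\neq k$, the image of $p_{jk}$ in $\Gamma_1$ does not lie in $A$.
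\end{lem}

\begin{proof}
We first claim that if $c,f\in\Z\Gamma_1$ are non-zero and $\supp(cf)\subseteq\supp(f)$, then $c\in\Z$. We use induction on $|\supp(f)|$. Multiplying on the right, we may assume that $1\in\supp(f)$. If the supports of $c$ and $f$ generate the trivial group, we are done. Otherwise let $\varphi$ map the group they generate onto $\Z$. Highest and lowest $\varphi$-degrees are additive in products, so $\varphi$ vanishes on $\supp(c)$. It is therefore non-constant on $\supp(f)$. The induction hypothesis applies to the part of $f$ of highest degree, and the claim follows.

We may assume that $j=1$. Suppose that $p=p_{1k}$ equals $a\in A$ in $\Gamma_1$. Taking Fox derivatives of $pa^{-1}\in\nc{W}$, we find $c\in\Z\Gamma_1$ such that
\[
\partial p/\partial z=c\,\partial W/\partial z
\]
for every generator $z$ outside $A$. By \cite{We}, the terms of $\partial W/\partial z$ are, up to sign, distinct elements of $\Gamma_1$, and $\partial p/\partial z$ is the sum of some of them. Taking $z=z_1^{\pm1}$ and applying the claim, we see that $c$ is a non-zero integer. But for $z=z_r^{\pm1}$ at least one term is missing from $\partial p/\partial z$, a contradiction.
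\end{proof}

\begin{lem}\label{free}
For $m\ge2$, the subgroup $\langle A,W_1,\ldots,W_r\rangle$ of $\Gamma_m$ is the free product of $A$ and the $r$ cyclic groups $\langle W_j\rangle$ of order $m$.
\end{lem}

\begin{proof}
We use the theorem of Gerstenhaber and Rothaus \cite{GR}: a finite system of equations with coefficients in a unitary group $\mathrm U(n)$ has a solution in $\mathrm U(n)$ if the exponent sum vectors of the equations are linearly independent. By compactness, the same holds for infinite systems.

Let $X$ be the covering of the presentation complex of $\Gamma_1$ corresponding to $A$. The generators of $A$ form a rose $R$ at the base vertex. By asphericity, the inclusion $R\subseteq X$ is a homotopy equivalence, so $H_2(X,R)=0$. The fundamental group $\Pi$ of the $1$-skeleton of $X$ is the preimage of $A$ in $F_1$, and $\Pi=A*\Pi'$ with $\Pi'$ free.

For each $2$-cell $c$ choose $v_c\in\Pi$ in the conjugacy class of its boundary. The loop $W_j$ at the base vertex bounds a cell, and by Lemma~\ref{coset} these $r$ cells are distinct. For them we choose $v_c=W_j$. Since $H_2(X,R)=0$, the images of all the $v_c$ in $\Pi'/[\Pi',\Pi']$ are linearly independent.

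Let $H=A*\langle h_1\rangle*\cdots*\langle h_r\rangle$, with each $h_j$ of order $m$, and let $\rho\colon H\to\mathrm U(n)$ be a homomorphism. By the quoted theorem, $\rho|_A$ extends to a homomorphism of $\Pi$ which sends $W_j$ to $\rho(h_j)$ and all other $v_c$ to $1$. This extension kills every $v_c^m$, and these elements normally generate $\nc{W^m}$ in $\Pi$. So $\rho$ factors through the homomorphism $H\to\Gamma_m$ given by $h_j\mapsto W_j$. As $H$ is residually finite, that homomorphism is injective.
\end{proof}

For $m\ge2$ put $G_m=F/\nc{w^m}$. Linton \cite[\S1.2]{Lin}, building on \cite{HW,KL,W2}, proved that every finitely generated subgroup of $G_m$ is an intersection of subgroups of finite index. Call a $G_m$-set \emph{pure} if all cycles of $w$ on it have length $m$.

\begin{lem}\label{sep}
Let $H\le G_m$ be finitely generated, let $Z$ be a finite $H$-set whose point stabilizers are free groups, and let $\Sigma\subset G_m\smallsetminus H$ be finite. Then $Z$ embeds as an $H$-set in a finite pure $G_m$-set in such a way that $Z\cap Zg=\emptyset$ for all $g\in\Sigma$.
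\end{lem}

\begin{proof}
We may assume that $Z=H_0\backslash H$ with $H_0$ free of finite rank. We take the $G_m$-set $H_0N\backslash G_m$, where $N$ is a sufficiently small normal subgroup of finite index. The embedding and disjointness conditions ask that $H_0N$ avoid a finite subset of $G_m\smallsetminus H_0$. This can be arranged by Linton's theorem.

That theorem also applies to all subgroups of finite index in $H_0$. Hence the closure of $H_0$ in the profinite completion of $G_m$ is a free profinite group, and so is torsion-free. The element $w$ has order $m$ in the completion, so none of $w,\ldots,w^{m-1}$ is conjugate into this closure. By compactness, none is conjugate into $H_0N$ when $N$ is small enough. This says that the action is pure.
\end{proof}

\section{Many cycles of equal length}

\begin{prop}\label{equal}
Let $m\ge2$ and let $\tau$ be any type. Then $\tau+m^k\in\cM(w)$ for all sufficiently large $k$ for which this type is even.
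\end{prop}

It is enough to prove the following statement.

\begin{prop}\label{divis}
Let $m\ge2$, $D\ge1$, and let $\tau$ be an even type. Then $\tau+m^k\in\cM(w)$ for some $k\ge0$ divisible by $D$.
\end{prop}

Indeed, taking $\tau=m^2$ shows that $m^{k_0}\in\cM(w)$ for some $k_0>0$. Given any $\tau$, apply Proposition~\ref{divis} with $D=k_0$ to those types $\tau+m^i$, $0\le i<k_0$, which are even. Adding copies of $m^{k_0}$ then gives Proposition~\ref{equal}.

We prove Proposition~\ref{divis} by induction on the length of $w$, which we take to be cyclically reduced. If $w$ is a single letter, then $k=0$ will do. So we assume that $w$ involves at least two generators.

\subsection{The Magnus--Moldavanskii step}
Suppose that no generator occurring in $w$ has exponent sum zero. Choose two of them, $x$ and $y$, with exponent sums $a$ and $b$, and substitute $x\mapsto xt^{-b}$, $y\mapsto t^a$. The new word $w^*$ has exponent sum zero in $t$, and $\cM(w^*)\subseteq\cM(w)$. It is not a proper power: the substitution $y\mapsto t^a$ alone visibly preserves this property, and the remaining change is an automorphism. We replace $w$ by $w^*$.

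Thus in every case we may assume that $F$ has generators $t,x_1,x_2,\ldots$, that $t$ has exponent sum zero in $w$, and that $w$ has fewer occurrences of the $x_i^{\pm1}$ than the length of the original word.

Put $x_{i,n}=t^{-n}x_it^n$, and call $n$ the \emph{height} of this element. A conjugate of $w$ is a cyclically reduced word $W$ in the $x_{i,n}$ with $0\le n\le h$, in which both heights $0$ and $h$ occur. It is not a proper power, and the induction hypothesis applies to it. If $h=0$, we are done, so assume $h\ge1$.

Let $F_1$ be the free group on all $x_{i,n}$ with $0\le n\le h$. Let $A$ and $B$ be generated by those with $n<h$ and $n>0$ respectively. We use the notation of Section~4. The group $G_m$ is the HNN extension of $\Gamma_m$ along the isomorphism $A\to B$ which raises heights by one \cite[IV.5]{LyS}. In particular, $\Gamma_m\le G_m$.

Let $\mathcal B$ be the free abelian group on the isomorphism classes of finite transitive $A$-sets, and write $[T]\in\mathcal B$ for the class of a finite $A$-set $T$. A finite $F_1$-set $Y$ gives two $A$-sets: the restriction $Y_A$, and the restriction $Y_B$ pulled back along $A\to B$. Put
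\[
\partial Y=[Y_A]-[Y_B].
\]
Then $Y$ extends to an $F$-set if and only if $\partial Y=0$, and in that case $t$ can be any isomorphism $Y_A\to Y_B$.

Call $Y$ \emph{admissible} if it is even and $W$ has type $m^k$ on it with $D\mid k$. The elements $\partial Y$, for $Y$ admissible, form a submonoid $\Lambda$ of $\mathcal B$. Let $\Lambda_0=\Lambda\cap(-\Lambda)$, a subgroup of $\mathcal B$. Note that the union of $2D$ copies of a finite pure $G_m$-set is admissible, and has $\partial=0$.

\subsection{Changing one generator}
Let $a$ be a generator of $A$. An \emph{$a$-change} is a pair $(T,T')$ of actions of $A$ on the same finite set which agree on all generators other than $a$. Its \emph{sign} is the product of the signs of $a$ in the two actions, and its \emph{value} is $[T']-[T]$. For the elements $u_j$ in \eqref{syll}, put
\[
\gamma_j=u_j^{T'}\,(u_j^{T})^{-1},
\]
where the superscript indicates the action. Two $a$-changes are \emph{similar} if they have the same sign and, for every $j$, their permutations $\gamma_j$ have the same type apart from fixed points.

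\begin{lem}\label{trade}
Let $\delta_1,\delta_2$ be the values of two similar $a$-changes. Then $\delta_1+\delta_2-\delta\in\Lambda$, where $\delta=0$ if $a$ has height $0$, and otherwise $\delta$ is the value of some even change of a generator of smaller height.
\end{lem}

\begin{proof}
Let the changes be $(T_1,T_1')$ and $(T_2,T_2')$. Adding fixed points, we may assume that $|T_1|=|T_2|$. Let $T_3,\ldots,T_m$ be trivial $A$-sets of the same size, and put $Z=T_1\sqcup\cdots\sqcup T_m$. Making both changes gives an even $a$-change $(Z,Z')$ of value $\delta_1+\delta_2$. Let $\gamma_j\in\Sym(Z)$ be its associated permutations.

For each $j$ choose $h_j\in\Sym(Z)$ of order $m$ which permutes $T_1,\ldots,T_m$ cyclically in this order and carries $\gamma_j|_{T_1}$ to the inverse of $\gamma_j|_{T_2}$. This is possible by similarity. Then all cycles of both $h_j$ and $\gamma_jh_j$ have length $m$.

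By Lemma~\ref{free}, the action of $A$ on $Z$ extends to $H=\langle A,W_1,\ldots,W_r\rangle\le\Gamma_m$, with $W_j$ acting as $h_j$. The point stabilizers are torsion-free, hence free by the Kurosh subgroup theorem. The image of $H$ in $\Gamma_1$ is $A$, so Lemma~\ref{coset} shows that no $p_{jk}$ lies in $H$. By Lemma~\ref{sep}, $Z$ embeds in a finite pure $G_m$-set $Y$ with
\begin{equation}\label{disj}
Z\cap Zp_{jk}=\emptyset\qquad(j\ne k).
\end{equation}

Regard $Y$ as an $F_1$-set, and let $Y'$ be obtained by changing the action of $a$ on $Z$ to its action in $Z'$. We claim that all cycles of $W$ on $Y'$ have length $m$.

The cycles of $W$ correspond to those of the permutation $(y,j)\mapsto(yu_jz_j,j+1)$ of $Y\times\Z/r$, with lengths multiplied by $r$. Since $Z$ is $A$-invariant, this permutation changes only at pairs $(y,j)$ with $y\in Z$. Such a pair now goes to $(y\gamma_ju_jz_j,j+1)$. By \eqref{disj}, the next $r-1$ steps are unchanged, and they lead to $(y\gamma_jh_j,j)$. So the cycles meeting $Z\times\{j\}$ correspond to the cycles of $\gamma_jh_j$, and all other cycles are as before. This proves the claim.

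The generators have the same signs on $Y'$ as on $Y$. Hence the union of $Y'$ with $2D-1$ copies of $Y$ is admissible, and $\partial Y'\in\Lambda$. Finally, $[Y'_A]-[Y_A]=\delta_1+\delta_2$, and $\delta=[Y'_B]-[Y_B]$ has the form stated.
\end{proof}

\begin{lem}\label{even}
The value of every even change lies in $\Lambda_0$.
\end{lem}

\begin{proof}
We use induction on the height of the generator $a$ being changed. Let $\delta_1,\delta_2$ be the values of similar $a$-changes. Lemma~\ref{trade} and the induction hypothesis give $\delta_1+\delta_2\in\Lambda$. The reversed changes are also similar, so $\delta_1+\delta_2\in\Lambda_0$. Modulo $\Lambda_0$, therefore, the value of every $a$-change has order dividing $2$, and similar $a$-changes have the same value.

Let $(T,T')$ be an even $a$-change. Free groups are residually finite $3$-groups, so $A$ has a finite quotient $Q$ of odd order in which, for each $j$, the prefixes of $u_j$ have distinct images. The change $(Q\times T,Q\times T')$ is similar to the union of $|Q|$ copies of $(T,T')$. As $|Q|$ is odd, it has the same value as $(T,T')$ modulo $\Lambda_0$.

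In both of these actions on $Q\times T$, the generator $a$ acts by $(q,y)\mapsto(qa,ya_q)$ for certain $a_q\in\Sym(T)$. We can pass from one to the other by an even number of steps, each of which multiplies a single $a_q$ by a transposition.

Consider one such step. A path in $Q$ spelling $u_j$ crosses the edge $q\to qa$ at most once. The number of starting points for which it does so is the number $n_j$ of occurrences of $a^{\pm1}$ in $u_j$. So $\gamma_j$ is a product of $n_j$ disjoint transpositions. All the steps are therefore similar odd changes. Since their number is even, the sum of their values lies in $\Lambda_0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{divis}]
By induction, there is an even $F_1$-set $Y$ on which $W$ has type $\tau+m^k$ with $D\mid k$. The $A$-sets $Y_A$ and $Y_B$ are even and have the same underlying set, so they are joined by a sequence of even changes. By Lemma~\ref{even}, $-\partial Y\in\Lambda$. After adjoining an admissible set, we may thus assume that $\partial Y=0$.

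By Lemma~\ref{sep}, there is a finite pure $G_m$-set in which $A$ has a fixed point. Adjoin $2D$ copies of it to $Y$, and extend $Y$ to an $F$-set. If $t$ acts as an odd permutation, multiply it on the left by a transposition of two fixed points of $A$. We obtain an even $F$-set on which $w$ has the required type.
\end{proof}

\section{Proofs of the main results}

\begin{thm}\label{large}
If $w\ne1$ is not a proper power, then $\cM(w)$ contains all but finitely many of the even types which have no part equal to $1$.
\end{thm}

\begin{proof}
Suppose there is an infinite sequence of distinct such types outside $\cM(w)$. For each $m\ge2$, use Proposition~\ref{equal} to choose $k_m\ge1$ with $m^{k_m}\in\cM(w)$. Removing $m^{k_m}$ from an even type outside $\cM(w)$ leaves an even type outside $\cM(w)$.

Suppose first that the parts are unbounded along the sequence. For each $m<L(\emptyset)$, remove copies of $m^{k_m}$ until fewer than $k_m$ parts equal $m$. What remains has the form $\tau+(l_1,\ldots,l_s)$, where $\tau$ belongs to a fixed finite set, all $l_i\ge L(\emptyset)$, and $l_1$ is unbounded. This contradicts Proposition~\ref{long}.

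If the parts are bounded, then some $m\ge2$ occurs with unbounded multiplicity. Reduce the multiplicities of all other parts in the same way. What remains is $\tau+m^k$, with $\tau$ in a fixed finite set and $k$ unbounded. This contradicts Proposition~\ref{equal}.
\end{proof}

\begin{proof}[Proof of Theorem~A]
Write the type of an element of $\AAA_n$ as $\tau+1^k$, where $\tau$ has no part equal to $1$. If $\tau\in\cM(w)$, then the element lies in $w(\AAA_n)$. By Theorem~\ref{large}, only finitely many $\tau$ remain. For each of these, Theorem~\ref{small} applies once $n$ is large enough.
\end{proof}

\begin{proof}[Proof of Corollary~B]
Kielak and Linton \cite{KL} proved that a hyperbolic, virtually compact special group of cohomological dimension $2$ is virtually free-by-cyclic if its second $L^2$-Betti number vanishes. This Betti number vanishes for all one-relator groups \cite{DL}. The group $G_w$ has cohomological dimension at most $2$, and non-trivial free groups are free-by-cyclic. So Theorem~A applies whenever $G_w$ is hyperbolic and virtually compact special.

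In case (i), $G_w$ has these two properties by \cite{W1,Ag}. In case (ii), it has them by \cite{Lin0}. In case (iii), it is hyperbolic by \cite{OA1}, and hence virtually compact special by \cite{OA2}.
\end{proof}

We conclude by noting that the method reaches some words whose groups are not residually finite. Let $v$ satisfy the hypotheses of Theorem~A, put $N=\nc{v}$, and let $w\in v[N,N]$. The proof of Theorem~\ref{small} applies to $w$, with $G_v$ in place of $G_w$, because it uses only the class of the word in $N/[N,N]$. Also $w$ is not a proper power, since $G_v$ is torsion-free and this class is indivisible. Hence $w(\AAA_n)=\AAA_n$ for all large $n$. This includes the words $v^{2}(v^{-1})^{v^u}$, $u\in F$. When $u$ does not commute with $v$, their one-relator groups are the non-residually finite groups of \cite{BMT}.

\end{document}
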